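\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\def\Om{\Omega}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\P{\mathcal{P}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Payne's conjecture on convex domains]{Payne's nodal conjecture on convex domains of $\R^n$ and $\S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider sign-changing solutions of $-\Delta u=g(u)$ in a convex domain $\Om$ of dimension $n\ge2$, with $u=0$ on $\partial\Om$. For $g(u)=\lambda u$ we prove Payne's conjecture on every bounded convex domain of $\R^n$ and on convex domains of $\S^n$: the nodal set of a second eigenfunction reaches the boundary. The same holds for all higher Courant-sharp eigenfunctions. For $g(u)=qu\log|u|$ and every $q>0$, we obtain this conclusion for least-energy nodal solutions in smooth uniformly convex domains of $\R^n$. We also obtain it for the Lane--Emden equation with exponent close to $1$.
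\end{abstract}
\maketitle

\section{Introduction and Statement of the Main Result}

Let $n\ge2$ and let $M$ be either $\R^n$ or the unit sphere $\S^n$. Given a domain $\Om\subset M$, we consider sign-changing solutions of
\begin{equation}\tag{$P$}\label{P}
\begin{cases}
-\Delta u=g(u)&\text{in }\Om,\\
u=0&\text{on }\partial\Om.
\end{cases}
\end{equation}
For $g(s)=\lambda s$ this is the Dirichlet eigenvalue problem, whose eigenvalues we denote by $\lambda_1<\lambda_2\le\lambda_3\le\cdots$. We shall also treat the logarithmic nonlinearity $g(s)=qs\log|s|$, $q>0$, and the Lane--Emden nonlinearity $g(s)=|s|^{p-1}s$, $p>1$.

In this paper we show that convexity of $\Om$ prevents the nodal set of the lowest sign-changing solutions from being closed. We first fix the terminology.

\begin{definition}
A \emph{convex domain} of $\R^n$ is a nonempty bounded open convex set. A convex domain of $\S^n$ is the preimage of such a set under the central projection of an open hemisphere onto $\R^n$. A convex domain is \emph{uniformly convex} if its boundary is smooth and has positive definite second fundamental form.
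\end{definition}

\begin{definition}
The \emph{nodal set} of $u$ is $Z(u):=\{x\in\Om:u(x)=0\}$, and the \emph{nodal domains} are the components of $\Om\setminus Z(u)$. We say that $u$ has the \emph{Payne property} if $\overline{Z(u)}\cap\partial\Om\ne\emptyset$.
\end{definition}

In 1967 Payne \cite{Payne67} conjectured that second eigenfunctions of planar domains have this property. The question in higher dimension appears in Yau's list \cite{Yau}. Some hypothesis on $\Om$ is needed. A multiply connected planar counterexample was found by M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN}. Counterexamples for $n\ge3$ were given by Fournais \cite{Fournais}, and simply connected ones by Kennedy \cite{Kennedy}. For convex planar domains, after results of Payne \cite{Payne73} and Lin \cite{Lin87} under symmetry assumptions, the question was settled as follows.

\begin{theorem}[Melas \cite{Melas}, Alessandrini \cite{Alessandrini}]
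Every second eigenfunction of a convex domain of $\R^2$ has the Payne property.
\end{theorem}

Both proofs rely on the topology of curves in the plane. For $n\ge3$ the property is known in special classes of convex domains, notably long and thin ones (Jerison \cite{Jerison}) and symmetric ones (Damascelli \cite{Damascelli}). To our knowledge, the general convex case has remained open in every dimension $n\ge3$.

\medskip

For superlinear $g$, the role of second eigenfunctions is played by least-energy nodal solutions \cite{CCN,BartschWeth}. Write $v_+:=\max\{v,0\}$, $v_-:=\min\{v,0\}$, $G(s):=\int_0^sg$, and set
\begin{gather*}
J(v):=\int_\Om\Big(\frac12|\nabla v|^2-G(v)\Big),\qquad
N(v):=\int_\Om\big(|\nabla v|^2-vg(v)\big),\\
\M:=\{v\in H^1_0(\Om): v_\pm\ne0,\ N(v_+)=N(v_-)=0\}.
\end{gather*}
A \emph{least-energy nodal solution} is a solution of \eqref{P} which minimizes $J$ on $\M$. For suitable $g$, such solutions have the Payne property in balls and annuli (Aftalion and Pacella \cite{AftalionPacella}) and in Steiner symmetric domains (Bobkov and Kolonitskii \cite{BobkovKolonitskii}). Grumiau and Troestler \cite{GrumiauTroestler} proved it in smooth convex planar domains for the Lane--Emden equation with $p$ close to $1$.

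\subsection{Statement of the main result}
Let $\nu$ be the outward unit normal and let $\Om_\delta:=\{x\in\Om:d(x,\partial\Om)<\delta\}$. If $D$ is a union of nodal domains of $u$, we measure its presence at the boundary by
\[
\Theta(D):=\liminf_{\delta\downarrow0}\frac1\delta\int_{D\cap\Om_\delta}|\nabla u|^2 .
\]

\begin{theorem}\label{main}
Let $n\ge2$.
\begin{enumerate}[label=(\alph*)]
\item\label{lin} (Eigenvalue problem) Let $\Om$ be a convex domain of $\R^n$ or $\S^n$. Let $k\ge2$ and let $u$ be an eigenfunction for $\lambda_k$ with $k$ nodal domains. Then $\Theta(D)>0$ for at least two nodal domains $D$.
\item\label{log} (Logarithmic problem) Let $\Om\subset\R^n$ be uniformly convex, let $q>0$, and let $u$ be a least-energy nodal solution of \eqref{P} with $g(s)=qs\log|s|$. Then $\partial_\nu u$ takes both signs on $\partial\Om$.
\end{enumerate}
In both cases $u$ has the Payne property.
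\end{theorem}

\begin{corollary}\label{payne}
Every second Dirichlet eigenfunction of a convex domain of $\R^n$ or $\S^n$, $n\ge2$, has the Payne property. If the boundary is smooth, its normal derivative takes both signs.
\end{corollary}

\begin{corollary}\label{LE}
Let $\Om$ be a convex domain of $\R^n$ or $\S^n$ with smooth boundary. There is $p_0>1$ such that, for $1<p<p_0$, every least-energy nodal solution of \eqref{P} with $g(s)=|s|^{p-1}s$ has the Payne property.
\end{corollary}

\begin{remark}
Part \ref{lin} requires no smoothness or symmetry of $\Om$, and the eigenvalue may be multiple.
\end{remark}

\begin{remark}
The solutions in part \ref{log} exist; see Lemma \ref{nehari}. Multiplying $u$ by a constant, one covers $g(s)=\lambda s+qs\log|s|$ for every $\lambda\in\R$. In this sense the eigenvalue problem is the endpoint $q=0$ of the logarithmic family.
\end{remark}

\begin{remark}
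In Corollary \ref{LE} the number $p_0$ depends on $\Om$, and we do not reach the whole subcritical range.

\medskip
\textbf{Open problem.} Does Corollary \ref{LE} hold for every subcritical $p>1$?
\end{remark}

\subsection{Strategy of the proof}
Sections \ref{s4} and \ref{s5}, used for part \ref{log}, follow the work of Grossi, Provenzano and Raom \cite{GPR} on positive Lane--Emden solutions in convex domains of $\S^2$. They keep the domain fixed and deform the nonlinearity, beginning at the first eigenfunction. A boundary lemma and a constant rank theorem then keep the Hessian of the transformed solution definite along the deformation. This scheme has its roots in \cite{CaffarelliFriedman,KorevaarLewis,Lin94}.

We use the definiteness of such a Hessian to study \emph{sign-changing} solutions. Let $\varphi$ be a positive solution, or the first eigenfunction in the linear case, and set
\[
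H:=-\nabla^2\log\varphi,\qquad R:=\varphi\,\nabla(u/\varphi).
\]
The field $R$ vanishes on $\partial\Om$ and equals $\nabla u$ on $Z(u)$. We use its components as test functions for the form $Q(v)=\int_\Om\big(|\nabla v|^2-\frac{g(u)}{u}v^2\big)$. There are four ingredients, with $q=0$ in the linear case.
\begin{enumerate}[(I)]
\item The sum of $Q$ over the components of $R$ is $\int_\Om\big(q|R|^2-2H(R,R)\big)$. This comes from Lemma \ref{identity}.
\item If $\Theta(D)=0$, these components are $Q$-orthogonal to $u\mathbf 1_D$; see Lemma \ref{orth}.
\item $H$ is large near $\partial\Om$, and a constant rank argument improves $H\ge0$ to $H>\frac q2I$; see Lemma \ref{boundary} and Theorem \ref{rank}.
\item A positive solution with $H\ge0$ exists for every $q$. For $q=0$ this is classical, and for $q>0$ we obtain it by continuation; see Theorem \ref{branch}.
\end{enumerate}
By (I), (III) and (IV), some component of $R$ is a negative direction of $Q$. By (II), a closed nodal set would make this direction incompatible with the variational characterization of $u$.

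Several of these devices have precedents. The quotient $u/\varphi$ was combined with log-concavity by Singer, Wong, Yau and Yau \cite{SWYY}. Ingredient (I) is a weighted Bochner formula. Klartag \cite{Klartag} and Barthe and Klartag \cite{BartheKlartag} used that formula, with derivatives of an eigenfunction as test functions, to show that the gradient of a first nontrivial eigenfunction of a log-concave measure has nonzero mean. Derivatives of $u$ are used in nodal problems in \cite{Payne73,Lin87,Melas,AftalionPacella}. The new point is (II), which replaces the zero-mean condition by orthogonality to a nodal piece of $u$.

\subsection{Organization of the paper}
\begin{itemize}
\item Section \ref{s2} collects notation and known facts.
\item Section \ref{s3} establishes (I) and (II).
\item Section \ref{s4} contains the boundary lemma and the constant rank theorem.
\item Section \ref{s5} carries out the continuation in $q$.
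\item Section \ref{s6} proves Theorem \ref{main} and its corollaries.
\item Section \ref{s7} discusses the scope of the method.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Geometric framework and conventions}
Integrals are over $\Om$ unless otherwise indicated, and $\nabla^2$ is the covariant Hessian. Central projection maps geodesics to lines and preserves definiteness of the second fundamental form. Hence, in both geometries, a convex domain is Lipschitz and is an increasing union of uniformly convex domains $\Om^j\Subset\Om$. Its eigenfunctions are analytic in $\Om$ and continuous on $\overline\Om$.

Integration along segments in Lipschitz boundary charts gives, for small $\delta$,
\begin{equation}\label{collar}
\int_{\Om_\delta}\zeta^2\le C\delta^2\int_{\Om_{C\delta}}|\nabla\zeta|^2\qquad\text{for all }\zeta\in H^1_0(\Om).
\end{equation}
We fix cutoffs $\eta_\delta\in C_c^\infty(\Om)$ with $0\le\eta_\delta\le1$, $\eta_\delta=1$ on $\Om\setminus\Om_\delta$, $|\nabla\eta_\delta|\le C\delta^{-1}$ and $|\Delta\eta_\delta|\le C\delta^{-2}$. By \eqref{collar}, $\eta_\delta\zeta\to\zeta$ in $H^1_0(\Om)$ for every $\zeta\in H^1_0(\Om)$.

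Let $\K$ be the following finite family of Killing fields:
\[
\K:=\{\partial_1,\dots,\partial_n\}\ \text{ on }\R^n,\qquad
\K:=\{x_i\partial_j-x_j\partial_i\}_{1\le i<j\le n+1}\ \text{ on }\S^n.
\]
Each $K\in\K$ is divergence free and commutes with $\Delta$. For a vector field $R$ we write $R_K:=\langle R,K\rangle$ and, in an orthonormal frame, $|dR|^2:=\sum_{i<j}(\nabla_iR_j-\nabla_jR_i)^2$.

\begin{lemma}\label{killing}
If $R$ is a vector field of class $H^1_0$ on $\Om$, then
\[
\sum_{K\in\K}R_K^2=|R|^2,\qquad \sum_{K\in\K}\int|\nabla R_K|^2=\int\big((\dv R)^2+|dR|^2\big).
\]
\end{lemma}

\begin{proof}
By density we may take $R$ smooth with compact support. The Weitzenb\"ock formula gives
\[
\int\big((\dv R)^2+|dR|^2\big)=\int\big(|\nabla R|^2+\operatorname{Ric}(R,R)\big),
\]
which settles the Euclidean case. On $\S^n$, the $R_K$ are the coordinates of $x\wedge R\in\Lambda^2\R^{n+1}$, whose norm is $|R|$. The derivative of $x\wedge R$ along a tangent vector $e$ is the orthogonal sum $e\wedge R+x\wedge\nabla_eR$. Summing over an orthonormal frame, we get $\sum_K|\nabla R_K|^2=(n-1)|R|^2+|\nabla R|^2$, as required.
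\end{proof}

\subsection{Log-concavity of the first eigenfunction}
We denote by $\varphi_1$ the positive first eigenfunction with $\|\varphi_1\|_2=1$.

\begin{proposition}[Brascamp--Lieb \cite{BrascampLieb} for $\R^n$, Lee--Wang \cite{LeeWang} for $\S^n$]\label{BL}
If $\Om\subset M$ is uniformly convex, then $\nabla^2\log\varphi_1\le0$ in $\Om$.
\end{proposition}

\subsection{The logarithmic problem}
In this subsection $\Om\subset\R^n$ is a smooth bounded domain and $g(s)=qs\log|s|$ with $q>0$, so that $G(s)=\frac q4(s^2\log s^2-s^2)$. The function $g$ has subcritical growth and is locally H\"older continuous with every exponent $\beta<1$. Thus $J\in C^1(H^1_0(\Om))$, and weak solutions belong to $C^{2,\beta}(\overline\Om)$. Moreover,
\begin{equation}\label{JM}
J(v)=\frac q4\int v^2\qquad\text{for }v\in\M.
\end{equation}
Fix a subcritical $r>2$. By the inequalities of Jensen and Sobolev,
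\begin{equation}\label{jensen}
\int e^2\log|e|\le\frac1{r-2}\log\int|e|^r\le C+\frac r{r-2}\log\|\nabla e\|_2
\qquad\text{if }e\in H^1_0(\Om),\ \|e\|_2=1.
\end{equation}
The next lemma is of a standard type; compare \cite{CCN,BartschWeth}.

\begin{lemma}\label{nehari}
Let $u\in\M$, $\zeta\in H^1_0(\Om)$ and $\sigma\in(0,1)$. For every small $\varepsilon>0$ there are $s,t\in[1-\sigma,1+\sigma]$ such that $su_++tu_-+\varepsilon\zeta\in\M$. Furthermore, $J$ attains its infimum on $\M$, and every minimizer solves \eqref{P}.
\end{lemma}

\begin{proof}
We have $N(su_\pm)=-qs^2\log s\,\|u_\pm\|_2^2$, which is positive at $s=1-\sigma$ and negative at $s=1+\sigma$. Set $v=su_++tu_-+\varepsilon\zeta$. The maps $v\mapsto v_\pm$ are continuous in $H^1_0$. So for small $\varepsilon$ we have $v_\pm\neq0$ on the square $[1-\sigma,1+\sigma]^2$, and $(N(v_+),N(v_-))$ keeps the above signs on its sides. The Poincar\'e--Miranda theorem gives the first claim.

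Write $v_\pm=t_\pm e_\pm$ with $t_\pm>0$ and $\|e_\pm\|_2=1$. Then $v\in\M$ means that $q\log t_\pm=E(e_\pm)$, where $E(e):=\int(|\nabla e|^2-qe^2\log|e|)$, and in that case $J(v)=\frac q4(t_+^2+t_-^2)$. On the unit sphere of $L^2$ the functional $E$ is coercive in $H^1_0$, by \eqref{jensen}, and weakly lower semicontinuous. The conditions $e_+\ge0\ge e_-$ and $e_+e_-=0$ pass to $L^2$ limits. Hence a minimizer $u$ exists.

Finally, $J(su_\pm)=(s^2-s^2\log s^2)J(u_\pm)\le J(u_\pm)$. If $J'(u)\zeta<0$ for some $\zeta$, then for small $\sigma$ and $\varepsilon$ we have $J(su_++tu_-+\varepsilon\zeta)<J(su_++tu_-)\le J(u)$ on the whole square. By the first claim, this contradicts minimality.
\end{proof}

\section{The test functions $\varphi\,\nabla(u/\varphi)$}\label{s3}

\subsection{An integral identity}
Let $\Om\subset M$ be a smooth bounded domain. Let $\varphi\in C^2(\overline\Om)$ satisfy $\varphi>0$ in $\Om$, and $\varphi=0$, $\partial_\nu\varphi<0$ on $\partial\Om$. We use the notation
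\[
\boxed{\,w:=-\log\varphi,\quad Y:=\nabla w,\quad H:=\nabla^2w,\quad a:=-\frac{\Delta\varphi}{\varphi},\quad Av:=\Delta v+av.\,}
\]
Note that $\Delta w=|Y|^2+a$.

\begin{lemma}\label{identity}
Let $v\in C^2(\overline\Om)$ vanish on $\partial\Om$, and set $f:=v/\varphi$ and $R:=\varphi\nabla f$. Then $f$ and $R$ are of class $C^1(\overline\Om)$, $R=0$ on $\partial\Om$, and
\begin{align}
\int|R|^2&=-\int v\,Av,\label{id1}\\
\sum_{K\in\K}\int|\nabla R_K|^2&=\int\big((Av)^2+a|R|^2-2H(R,R)\big).\label{id2}
\end{align}
\end{lemma}

\begin{proof}
In normal coordinates $(y,d)$ near $\partial\Om$, the function $v/d=\int_0^1(\partial_dv)(y,sd)\,ds$ is $C^1$ up to the boundary. The same holds for $\varphi/d$, which is bounded away from zero. Hence $f\in C^1(\overline\Om)$. Therefore $R=\nabla v-f\nabla\varphi$ is $C^1$ on $\overline\Om$ and $|R|\le C\varphi$. In particular, all the integrands below are bounded.

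We have
\begin{equation}\label{divform}
\dv(\varphi^2\nabla f)=\varphi\,Av.
\end{equation}
Multiplying by $f$ and integrating gives \eqref{id1}. From \eqref{divform} and $\nabla\varphi=-\varphi Y$ we also obtain
\[
\dv R=Av+\langle Y,R\rangle,\qquad |dR|^2=|Y|^2|R|^2-\langle Y,R\rangle^2 .
\]
By Lemma \ref{killing},
\begin{equation}\label{step}
\sum_{K\in\K}\int|\nabla R_K|^2=\int\big((Av)^2+2\langle Y,R\rangle Av+|Y|^2|R|^2\big).
\end{equation}
Now consider the field
\[
X:=\varphi^2\big(2\langle Y,\nabla f\rangle\nabla f-|\nabla f|^2Y\big),
\]
which is $C^1$ in $\Om$ and satisfies $|X|\le C\varphi$. We compute $\dv X$ using \eqref{divform} and $\dv(\varphi^2Y)=\varphi^2(a-|Y|^2)$. The two terms $\pm2\varphi^2\nabla^2f(Y,\nabla f)$ cancel, and we get
\[
\dv X=2\langle Y,R\rangle Av+2H(R,R)-(a-|Y|^2)|R|^2 .
\]
Subtracting $\int\dv X=0$ from the right-hand side of \eqref{step} gives \eqref{id2}.
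\end{proof}

For eigenfunctions, the resulting inequality holds on arbitrary convex domains.

\begin{proposition}\label{negative}
Let $\Om\subset M$ be a convex domain, let $u$ be an eigenfunction with eigenvalue $\lambda>\lambda_1$, and let $R:=\varphi_1\nabla(u/\varphi_1)$. Then $R_K\in H^1_0(\Om)$ for all $K\in\K$, and
\[
\sum_{K\in\K}\int\big(|\nabla R_K|^2-\lambda R_K^2\big)<0 .
\]
\end{proposition}

\begin{proof}
Normalize $\|u\|_2=1$, and set $\gamma:=\lambda-\lambda_1$ and $H:=-\nabla^2\log\varphi_1$.

\smallskip
\textit{Step 1. Approximation.} Let $\Om^j\Subset\Om$ be uniformly convex domains increasing to $\Om$, with normalized first eigenpairs $(\lambda^j,\varphi^j)$. Functions on $\Om^j$ are extended by zero. Since $\bigcup_jH^1_0(\Om^j)$ is dense in $H^1_0(\Om)$, we have $\lambda^j\to\lambda_1$ and $\varphi^j\to\varphi_1$ in $H^1_0(\Om)$.

Let $v^j\in C^\infty(\overline{\Om^j})$ solve $-\Delta v^j=\lambda u$ in $\Om^j$ with $v^j=0$ on $\partial\Om^j$. This is the projection of $u$ onto $H^1_0(\Om^j)$ for the Dirichlet inner product, so $v^j\to u$ in $H^1_0(\Om)$. By interior estimates, both sequences also converge in $C^\infty_{\rm loc}(\Om)$. Hence
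\[
R^j:=\varphi^j\nabla(v^j/\varphi^j)\to R,\qquad H^j:=-\nabla^2\log\varphi^j\to H
\]
locally uniformly. By Proposition \ref{BL}, $H^j\ge0$, and therefore $H\ge0$.

The functions $(\Delta v^j+\lambda^jv^j)\mathbf 1_{\Om^j}$ converge to $-\gamma u$ in $L^2(\Om)$. Lemma \ref{identity} on $\Om^j$ thus yields
\[
\int_{\Om^j}|R^j|^2\to\gamma,\qquad
\sum_{K}\int_{\Om^j}|\nabla R^j_K|^2+2\int_{\Om^j}H^j(R^j,R^j)\to\gamma^2+\lambda_1\gamma=\lambda\gamma .
\]
So $R^j_K$ is bounded in $H^1_0(\Om)$, and converges to $R_K$ weakly in $H^1_0$ and strongly in $L^2$. In particular $\int|R|^2=\gamma$. By lower semicontinuity and Fatou's lemma,
\[
\sum_K\int\big(|\nabla R_K|^2-\lambda R_K^2\big)\le-2\int H(R,R).
\]

\textit{Step 2. $\int H(R,R)>0$.} Choose a smooth function $b$ on $\overline\Om$ with $\nabla^2b>0$. On $\R^n$ take $b=|x|^2$. On $\S^n$ take $b=-\langle x,o\rangle$, where $o$ is the centre of an open hemisphere containing $\overline\Om$. The function $-\log\varphi_1-b$ tends to $+\infty$ at $\partial\Om$. At its minimum point $H\ge\nabla^2b>0$, so $H>0$ on some ball $B\subset\Om$.

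If $R\equiv0$ on $B$, then $u$ is a multiple of $\varphi_1$ there, and so $\lambda u=\lambda_1u$ on $B$. This forces $u=0$ on $B$, which is impossible by analyticity.
\end{proof}

\subsection{Orthogonality to interior nodal domains}

\begin{lemma}\label{orth}
Let $\Om\subset M$ be a convex domain and let $g(s)=\lambda s$ or $g(s)=qs\log|s|$. Let $u\in C^2(\Om)\cap C(\overline\Om)\cap H^1_0(\Om)$ solve \eqref{P}. Let $D$ be a union of nodal domains with $\Theta(D)=0$, and set $\psi:=u\mathbf 1_D$. If $K\in\K$ and $y\in C^1(\Om)$ are such that $\zeta:=Ku+yu\in H^1_0(\Om)$, then
\[
\ell(\zeta):=\int\big(\langle\nabla\psi,\nabla\zeta\rangle-g(\psi)\zeta\big)=0 .
\]
\end{lemma}

No regularity of the nodal set is required. Note that $R_K=Ku+(Kw)u$ has the form considered in the lemma.

\begin{proof}
Since $u=0$ on $\partial D$, the function $\psi$ is locally Lipschitz, belongs to $H^1_0(\Om)$, and satisfies $\nabla\psi=\mathbf 1_D\nabla u$ a.e. Let $\eta=\eta_\delta$. Testing the equation with $\eta y\psi$ gives
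\begin{equation}\label{o1}
\ell(\eta yu)=\int\big(\langle\nabla u,\nabla(\eta y\psi)\rangle-g(u)\eta y\psi\big)=0 .
\end{equation}
To compute $\ell(\eta Ku)$, write
\[
\langle\nabla\psi,\nabla(\eta Ku)\rangle
=K\psi\,\langle\nabla\psi,\nabla\eta\rangle+\langle\nabla(\eta\psi),\nabla Ku\rangle-\psi\langle\nabla\eta,\nabla Ku\rangle .
\]
As $K$ is divergence free and commutes with $\Delta$, we have $\int\langle\nabla\chi,\nabla Ku\rangle=\int K\chi\,\Delta u$ for $\chi\in C_c^\infty(\Om)$. By approximation this also holds for $\chi=\eta\psi$. Using the equation and integrating by parts, we find
\begin{align*}
\int\langle\nabla(\eta\psi),\nabla Ku\rangle&=-\int g(\psi)K(\eta\psi)=\int\big(G(\psi)-\psi g(\psi)\big)K\eta,\\
-\int\psi\langle\nabla\eta,\nabla Ku\rangle&=\int K\psi\,\big(\langle\nabla\psi,\nabla\eta\rangle+\psi\Delta\eta\big),\\
-\int g(\psi)\eta Ku&=\int G(\psi)K\eta .
\end{align*}
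Together with \eqref{o1}, these identities give
\[
\ell(\eta\zeta)=\int K\psi\,\big(2\langle\nabla\psi,\nabla\eta\rangle+\psi\Delta\eta\big)+\int\big(2G(\psi)-\psi g(\psi)\big)K\eta .
\]
Both integrands vanish outside $\Om_\delta$, and $2G(s)-sg(s)$ equals $0$ or $-qs^2/2$. By Young's inequality and \eqref{collar},
\[
|\ell(\eta_\delta\zeta)|\le\frac C\delta\int_{\Om_\delta}|\nabla\psi|^2+\frac C{\delta^3}\int_{\Om_\delta}\psi^2
\le\frac {C'}\delta\int_{D\cap\Om_{C'\delta}}|\nabla u|^2 .
\]
The right-hand side tends to zero along a sequence $\delta\downarrow0$, while $\ell(\eta_\delta\zeta)\to\ell(\zeta)$.
\end{proof}

On smooth domains, the hypothesis $\Theta(D)=0$ can be read from the normal derivative.

\begin{lemma}\label{thin}
Let $\Om$ be smooth and let $u\in C^2(\overline\Om)$ satisfy $u=0$ and $\partial_\nu u\ge0$ on $\partial\Om$. Then $\Theta(\{u>0\})=0$.
\end{lemma}

\begin{proof}
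Let $x\in\Om_\delta$ with $u(x)>0$, and let $z\in\partial\Om$ be a nearest point, at distance $d$. From $0<u(x)=-d\,\partial_\nu u(z)+O(d^2)$ we get $|\nabla u(z)|=\partial_\nu u(z)\le Cd$. Hence $|\nabla u|\le C\delta$ on $\{u>0\}\cap\Om_\delta$.
\end{proof}

\section{Full rank near the boundary and a Constant Rank result}\label{s4}

In this section and the next one,
\[
\boxed{\Om\subset\R^n\text{ is uniformly convex.}}
\]
Fix $\alpha\in(0,1)$ and let $C^{2,\alpha}_0:=\{\varphi\in C^{2,\alpha}(\overline\Om):\varphi=0\text{ on }\partial\Om\}$. Let $\P\subset C^{2,\alpha}_0$ be the open set of functions with $\varphi>0$ in $\Om$ and $\partial_\nu\varphi<0$ on $\partial\Om$. For $q\ge0$ we look for pairs $(\mu,\varphi)\in\R\times\P$ solving
\begin{equation}\tag{$P_q$}\label{Pq}
-\Delta\varphi=\mu\varphi+q\varphi\log\varphi\quad\text{in }\Om,\qquad\int\varphi^2=1 .
\end{equation}
Such a solution is called \emph{log-concave} if $H=-\nabla^2\log\varphi\ge0$ in $\Om$. By Proposition \ref{BL}, $(\lambda_1,\varphi_1)$ is a log-concave solution for $q=0$.

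We begin with a version of the classical boundary lemma; compare \cite{CaffarelliFriedman} and \cite[Lemma 4.1]{GPR}.

\begin{lemma}\label{boundary}
For each $\varphi\in\P$ there are $c,\delta>0$ and a neighborhood $\mathcal U\subset\P$ of $\varphi$ such that $-\nabla^2\log\tilde\varphi\ge (c/\tilde\varphi)I$ in $\Om_\delta$ for all $\tilde\varphi\in\mathcal U$.
\end{lemma}

\begin{proof}
On $\partial\Om$, a nonzero vector $\tau\perp\nabla\varphi$ is tangent, and $-\nabla^2\varphi(\tau,\tau)=|\nabla\varphi|\,\mathrm{II}(\tau,\tau)>0$. By compactness there are $\Lambda,c>0$ such that
\[
-\nabla^2\varphi+\Lambda\,\nabla\varphi\otimes\nabla\varphi\ge2cI\quad\text{on }\partial\Om .
\]
If $\delta$ and $\mathcal U$ are small, then in $\Om_\delta$ every $\tilde\varphi\in\mathcal U$ satisfies the same inequality with $c$ in place of $2c$, and also $\tilde\varphi\le1/\Lambda$. The claim follows from
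$-\tilde\varphi\,\nabla^2\log\tilde\varphi=-\nabla^2\tilde\varphi+\tilde\varphi^{-1}\nabla\tilde\varphi\otimes\nabla\tilde\varphi$.
\end{proof}

\begin{theorem}\label{rank}
Every log-concave solution of \eqref{Pq} satisfies $H>\frac q2I$ in $\Om$.
\end{theorem}

\begin{proof}
The function $w=-\log\varphi$ is smooth in $\Om$ and solves $\Delta w=|\nabla w|^2+\mu-qw$. Set $L:=\Delta-2\nabla w\cdot\nabla$. Differentiating twice, we obtain
\begin{equation}\label{LH}
LH=2H^2-qH .
\end{equation}
By Lemma \ref{boundary}, the least eigenvalue of $H$ tends to $+\infty$ at $\partial\Om$.

\smallskip
\textit{Step 1. Let $S=H$ or $S=H-\frac q2I$. If $S\ge0$ in $\Om$, then $S>0$ in $\Om$.}

By \eqref{LH}, $LS=2S^2-qS$ in the first case and $LS=2S^2+qS$ in the second. Fix a unit vector $e$. Since $S\ge0$, we have $|Se|^2\le(\operatorname{tr}S)S(e,e)$, and so
\[
L\big(S(e,e)\big)\le(2\operatorname{tr}S+q)\,S(e,e).
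\]
The function $S(e,e)$ is nonnegative in $\Om$ and positive near $\partial\Om$. By the strong maximum principle it is positive everywhere.

\smallskip
\textit{Step 2. Conclusion.} The least eigenvalue of $H$ attains its minimum $h$ at some $x_0\in\Om$, and $h>0$ by Step 1. Let $e$ be a corresponding unit eigenvector. Then $H(e,e)$ has a minimum at $x_0$, so \eqref{LH} gives $0\le2h^2-qh$. Hence $h\ge q/2$, and Step 1 applies to $H-\frac q2I$.
\end{proof}

\section{Continuation from the first eigenfunction}\label{s5}

\begin{theorem}\label{branch}
Problem \eqref{Pq} has a log-concave solution for every $q\ge0$.
\end{theorem}

\begin{corollary}\label{reference}
For every $q>0$ there is $\varphi\in\P$ with $-\Delta\varphi=q\varphi\log\varphi$ and $-\nabla^2\log\varphi>\frac q2I$ in $\Om$.
\end{corollary}

\begin{remark}
The existence of a log-concave solution was first proved by Gallo, Mosconi and Squassina \cite{GMS}, as a limit of solutions of Lane--Emden type problems. We give a direct proof by continuation in $q$. What we need later is the lower bound $q/2$. This is exactly the value of the Hessian for the Gaussian solutions on $\R^n$.
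\end{remark}

\begin{proof}[Proof of Theorem \ref{branch}]
Define $F:\R\times\R\times\P\to C^{0,\alpha}(\overline\Om)\times\R$ by
\[
F(q,\mu,\varphi):=\Big(\Delta\varphi+\mu\varphi+q\varphi\log\varphi,\ \int\varphi^2-1\Big).
\]
As in the proof of Lemma \ref{identity}, division by $\varphi_1$ is bounded from $C^{2,\alpha}_0$ to $C^1(\overline\Om)$. Moreover $\varphi_1\log\varphi_1\in C^{0,\beta}(\overline\Om)$ for every $\beta<1$. The formula
\[
\varphi\log\varphi=\frac{\varphi}{\varphi_1}\,\varphi_1\log\varphi_1+\varphi\log\frac{\varphi}{\varphi_1}
\]
then shows that $\varphi\mapsto\varphi\log\varphi$ is smooth from $\P$ to $C^{0,\beta}(\overline\Om)$. Thus $F$ is smooth. Taking $\beta>\alpha$, we see that $D_{(\mu,\varphi)}F$ is a compact perturbation of the isomorphism $(m,v)\mapsto(\Delta v,m)$.

\smallskip
\textit{Step 1. $D_{(\mu,\varphi)}F$ is invertible at every log-concave solution.}

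It suffices to prove injectivity. In the notation of Section \ref{s3} we have $a=\mu+q\log\varphi$, and an element $(m,v)$ of the kernel satisfies
\[
Av+qv+m\varphi=0,\qquad\int\varphi v=0 .
\]
Testing with $\varphi$ and using $A\varphi=0$ gives $m=0$. With $R=\varphi\nabla(v/\varphi)$, identity \eqref{id1} reads $\int|R|^2=q\int v^2$. Then \eqref{id2} becomes
\[
\sum_K\int\big(|\nabla R_K|^2-aR_K^2\big)=\int\big(q|R|^2-2H(R,R)\big).
\]
The left-hand side is nonnegative. Indeed, $\int(|\nabla\zeta|^2-a\zeta^2)=\int\varphi^2|\nabla(\zeta/\varphi)|^2\ge0$ for $\zeta\in C_c^\infty(\Om)$, and the inequality extends to $H^1_0(\Om)$ because $a\in L^r(\Om)$ for all $r<\infty$. Theorem \ref{rank} now forces $R\equiv0$. So $v$ is a multiple of $\varphi$, and therefore $v=0$.

\smallskip
\textit{Step 2. Local continuation.}

By the implicit function theorem, near a log-concave solution the zeros of $F$ form a $C^1$ curve parametrized by $q$. Nearby solutions on this curve have $H>0$. In $\Om_\delta$ this follows from Lemma \ref{boundary}. On the compact set $\Om\setminus\Om_\delta$ it follows from Theorem \ref{rank} and continuity.

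\smallskip
\textit{Step 3. A priori bounds.}

Consider a continuous, piecewise $C^1$ curve $q\mapsto(\mu,\varphi)$ of solutions on $[0,\bar q]$, starting at $(\lambda_1,\varphi_1)$. Differentiate \eqref{Pq} in $q$ and test with $\varphi$. Since $A\varphi=0$ and $\int\varphi\,\partial_q\varphi=0$, we get
\[
\frac{d\mu}{dq}=-\int\varphi^2\log\varphi\le|\Om| .
\]
Thus $\mu\le\lambda_1+\bar q|\Om|$. On the other hand, $\|\nabla\varphi\|_2^2=\mu+q\int\varphi^2\log\varphi$. By \eqref{jensen}, $\|\nabla\varphi\|_2$ and $|\mu|$ are bounded in terms of $\Om$ and any upper bound for $\bar q$. The nonlinearity being subcritical, elliptic regularity gives a bound for $\varphi$ in $C^{2,\beta}(\overline\Om)$ for each $\beta<1$.

\smallskip
\textit{Step 4. Conclusion.}

Let $q_*$ be the supremum of those $\bar q$ for which such a curve exists and consists of log-concave solutions. By Step 2, $q_*>0$. Suppose that $q_*<\infty$, and take endpoints $(q_j,\mu_j,\varphi^j)$ of such curves with $q_j\to q_*$. By Step 3, along a subsequence $\mu_j\to\mu_*$ and $\varphi^j\to\varphi_*$ in $C^{2,\alpha}_0$. The limit is nonnegative and satisfies the equations in \eqref{Pq} with $q=q_*$.

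We use the strong maximum principle and boundary lemma of V\'azquez \cite{Vazquez}. They state that a nonzero $\varphi\ge0$ with $\Delta\varphi\le b(\varphi)$ is positive in $\Om$, and has $\partial_\nu\varphi<0$ at boundary zeros, provided that $b$ is continuous and nondecreasing, $b(0)=0$, and $\int_0^1(sb(s))^{-1/2}ds=\infty$. Taking $b(s)=Cs\big(1+\max\{0,-\log s\}\big)$, we conclude that $\varphi_*\in\P$.

Log-concavity passes to the limit. By Step 2 there is a curve of log-concave solutions through $(q_*,\mu_*,\varphi_*)$, and by local uniqueness it contains $(q_j,\mu_j,\varphi^j)$ for large $j$. Joining the two curves at $q_j$, we go past $q_*$. This contradiction shows that $q_*=\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{reference}]
Multiply the solution given by Theorem \ref{branch} by $e^{\mu/q}$. This does not change $H$, so Theorem \ref{rank} gives the bound.
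\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]\hfill

\smallskip
\textit{$\bullet$ The eigenvalue problem.}

Let $Q(v,v'):=\int(\langle\nabla v,\nabla v'\rangle-\lambda_kvv')$ and $Q(v):=Q(v,v)$. Suppose that the conclusion fails. Then the nodal domains can be labelled $D_1,\dots,D_k$ so that $\Theta(D_j)=0$ for $j\le k-1$. Set $\psi_j:=u\mathbf 1_{D_j}$. Testing the equation with $\psi_j$, and using that the $D_j$ are disjoint, we get $Q(\psi_i,\psi_j)=0$ for all $i,j$.

By Proposition \ref{negative} there is $K\in\K$ such that $R_K\in H^1_0(\Om)$ and $Q(R_K)<0$. By Lemma \ref{orth}, $Q(\psi_j,R_K)=0$ for $j\le k-1$. Hence
\begin{equation}\label{span}
Q\Big(cR_K+\sum_{j=1}^{k-1}c_j\psi_j\Big)=c^2Q(R_K).
\end{equation}
In particular $R_K,\psi_1,\dots,\psi_{k-1}$ are linearly independent. Their span therefore contains some $v\ne0$ which is $L^2$-orthogonal to the first $k-1$ eigenfunctions.

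For such a function $Q(v)\ge0$, with equality only if $-\Delta v=\lambda_kv$. By \eqref{span}, the coefficient $c$ of $v$ vanishes and $Q(v)=0$. So $v$ is an eigenfunction which vanishes on the open set $D_k$. This contradicts analyticity.

\smallskip
\textit{$\bullet$ The logarithmic problem.}

Suppose that $\partial_\nu u$ does not take both signs. Replacing $u$ by $-u$ if necessary, we may assume $\partial_\nu u\ge0$. Then $\Theta(\{u>0\})=0$ by Lemma \ref{thin}. Let $\varphi$ be given by Corollary \ref{reference}, and set $f:=u/\varphi$ and $R:=\varphi\nabla f$.

Let $\mathcal V$ be the space of those $v\in H^1_0(\Om)$ which vanish a.e.\ on $Z(u)$ and satisfy $\int_{\{u\ne0\}}v^2\big|\log|u|\big|<\infty$. It contains $u_\pm$. On $\mathcal V$ we define
\[
Q(v,v'):=\int\langle\nabla v,\nabla v'\rangle-q\int_{\{u\ne0\}}vv'\log|u|,\qquad Q(v):=Q(v,v).
\]

\textit{Step 1. $R_K\in\mathcal V$ for all $K$, and $Q(R_K)<0$ for some $K$.}

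Here $a=q\log\varphi$ and $Au=-q\varphi f\log|f|$. Multiply \eqref{divform} by $\frac12f\log(f^2+\varepsilon^2)$ and integrate:
\[
\int|R|^2\Big(\frac12\log(f^2+\varepsilon^2)+\frac{f^2}{f^2+\varepsilon^2}\Big)
=\frac q2\int\varphi^2f^2\log|f|\,\log(f^2+\varepsilon^2).
\]
The function $f$ is bounded, and $R=0$ a.e.\ on $\{f=0\}$. Letting $\varepsilon\downarrow0$, by monotone and dominated convergence we find that $|R|^2\log|f|$ is integrable and that
\[
q\int|R|^2(1+\log|f|)=\int(Au)^2 .
\]
Since $|R|^2\log\varphi$ is bounded, $R_K\in\mathcal V$. Inserting the last identity in \eqref{id2}, we obtain
\[
\sum_KQ(R_K)=\int\big(q|R|^2-2H(R,R)\big).
\]
As $f$ changes sign, $R\not\equiv0$. Since $H>\frac q2I$, the sum is negative. We fix $K$ with $Q(R_K)<0$.

\smallskip
\textit{Step 2. $Q(su_++tu_-+\varepsilon R_K)=\varepsilon^2Q(R_K)$ for all $s,t,\varepsilon$.}

The equation says that $Q(u,v)=0$ for all $v\in\mathcal V$. Since $Q(u_+,u_-)=0$, it follows that $Q(u_\pm)=0$. Lemma \ref{orth} gives $Q(u_+,R_K)=0$, and then $Q(u_-,R_K)=0$ by subtraction.

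\smallskip
\textit{Step 3. Conclusion.}

By convexity, $\tau\log\tau-\tau\ge\tau\log\tau_0-\tau_0$ for $\tau\ge0$ and $\tau_0>0$. Taking $\tau=v^2$ and $\tau_0=u^2$, and recalling \eqref{JM}, we get
\[
J(v)\le\frac12Q(v)+\frac q4\int u^2=\frac12Q(v)+J(u)\qquad\text{for all }v\in\mathcal V .
\]
By Lemma \ref{nehari}, there are $\varepsilon>0$ and $s,t$ such that $v=su_++tu_-+\varepsilon R_K\in\M$. By Steps 1 and 2, $J(v)<J(u)$. This contradicts the minimality of $u$.

\smallskip
\textit{$\bullet$ The Payne property.}

Suppose that $Z(u)$ is a compact subset of $\Om$. Using central projection in the spherical case, we may assume that $0\in\Om\subset\R^n$ and $Z(u)\subset\theta\overline\Om$ for some $\theta<1$. Since $n\ge2$, the set $\Om\setminus\theta\overline\Om$ is connected, so it lies in a single nodal domain. In case \ref{lin}, all the other nodal domains would have $\Theta=0$. In case \ref{log}, $\partial_\nu u$ would not take both signs. Both possibilities have just been excluded.
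\end{proof}

\begin{proof}[Proof of Corollary \ref{payne}]
A second eigenfunction $u$ changes sign. By Courant's theorem, its nodal domains are exactly $\{u>0\}$ and $\{u<0\}$. Theorem \ref{main}\,\ref{lin} with $k=2$ gives the Payne property and shows that $\Theta>0$ for both sets. If $\partial\Om$ is smooth, Lemma \ref{thin} applied to $u$ and to $-u$ shows that $\partial_\nu u$ takes both signs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{LE}]
We use the limit $p\to1$, as in \cite{BBGV,GrumiauTroestler}. Suppose that least-energy nodal solutions $u_p$ fail the Payne property along a sequence $p\downarrow1$. Set $v_p:=u_p/\|u_p\|_{p+1}$ and $\Lambda_p:=\|u_p\|_{p+1}^{p-1}$. Then
\[
-\Delta v_p=\Lambda_p|v_p|^{p-1}v_p,\qquad \|\nabla v_p\|_2^2=\Lambda_p,\qquad
J(u_p)=\Big(\frac12-\frac1{p+1}\Big)\Lambda_p^{\frac{p+1}{p-1}} .
\]
Let $e$ be a second eigenfunction. Comparing $u_p$ with the element of $\M$ of the form $se_++te_-$, $s,t>0$, we get
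\[
\Lambda_p\le2^{\frac{p-1}{p+1}}\max_\pm\frac{\|\nabla e_\pm\|_2^2}{\|e_\pm\|_{p+1}^2}\longrightarrow\lambda_2 .
\]
By elliptic regularity, a subsequence of $v_p$ converges in $C^1(\overline\Om)$ to an eigenfunction $v$ with $\|v\|_2=1$ and eigenvalue at most $\lambda_2$.

If $v=\pm\varphi_1$, Hopf's lemma shows that $v_p$ has one sign for $p$ close to $1$, which is false. So $v$ is a second eigenfunction, and $\partial_\nu v$ takes both signs by Corollary \ref{payne}. The same is then true of $\partial_\nu u_p$ for $p$ close to $1$. As in the last part of the proof of Theorem \ref{main}, this implies the Payne property, a contradiction.
\end{proof}

\section{Generalizations and Further Directions}\label{s7}

\subsection{Relaxation of the convexity hypothesis}
On a smooth bounded domain, the proof of Theorem \ref{main}\,\ref{lin} uses convexity only to ensure that $\int H(R,R)>0$. It therefore gives a necessary condition for counterexamples. If a second eigenfunction $u$ of such a domain has a nodal domain $D\Subset\Om$, then
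\[
\int\varphi_1^2\,\nabla^2\log\varphi_1\big(\nabla(u/\varphi_1),\nabla(u/\varphi_1)\big)\ge0 .
\]
We make no claim about Payne's conjecture for nonconvex simply connected planar domains.

\subsection{Other geometries and nonlinearities}
Lemma \ref{killing} rests on a family of Killing fields with $\sum_KR_K^2=|R|^2$. In hyperbolic space the corresponding invariant sum contains terms of both signs, so the argument does not carry over, even when $\varphi_1$ is log-concave.

For the Lane--Emden equation, ingredient (II) remains available. The obstacle is in (I): the difference $g(u)/u-g(\varphi)/\varphi$ is no longer a function of $u/\varphi$ alone. We do not know whether the convexity of $\varphi^{(1-p)/2}$, established in \cite{Lin94,GPR}, can control the additional terms.

\end{document}
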